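\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bG}{\mathbb G}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\bv}{\mathbf v}
\newcommand{\Sk}{\mathrm{Sk}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Finiteness of Calabi--Yau families with a maximal degeneration}
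\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Shafarevich finiteness theorem for families of Calabi--Yau manifolds with a semistable maximal degeneration, in which neither the deformation class nor a polarization is fixed. In particular, a Picard--Fuchs equation has only finitely many such realizations in each dimension, up to twists. The main step is to construct a polarization whose degree is bounded in terms of the Yukawa coupling. The proof uses the multi-degenerations and valuatively independent bases of Blum and Liu.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A question of Yau asks whether Calabi--Yau manifolds of a given dimension fall into finitely many deformation classes. By the Koll\'ar--Matsusaka theorem \cite{KM83}, it would suffice to find an ample line bundle of bounded degree on some member of each class. The difficulty is that the canonical bundle supplies no candidate. Finiteness is known for manifolds with suitable fibrations \cite{Gro94,FHS,EFG}, for threefolds with given cubic form and second Chern class \cite{Wil,BI,BII}, and for manifolds with a uniformly noncollapsed Ricci-flat metric \cite{DL26}.
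\medskip

The same difficulty arises in the Shafarevich problem, which concerns families over a fixed curve. Families of Calabi--Yau manifolds with a point of maximally unipotent monodromy are rigid, and their moduli maps form a finite set once a Hilbert polynomial is fixed \cite{Zha04,LTYZ05,LTYZ10}; see also \cite{ELT24}. Fixing that polynomial, however, already confines the fibers to finitely many deformation classes. These results leave open whether a single Picard--Fuchs equation could be shared by infinitely many topologically distinct manifolds.
\medskip

In a different direction, Blum and Liu \cite{BL26} showed that the filtrations defined by the essential skeleton of a degeneration can be diagonalized simultaneously. Their proof places any finite set of divisorial points of the skeleton in one flat equivariant family. Their theorem is an input to Li's solution of the metric SYZ conjecture \cite{Li26}.
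\medskip

In this paper, we use the central fiber of that family to construct polarizations. Starting with an ample line bundle of uncontrolled degree, we degenerate the manifold to a union of toric varieties whose combinatorics is controlled by the monodromy alone. This union carries a second ample line bundle of bounded degree, which deforms to the original manifold. As a result, we obtain Shafarevich finiteness across all deformation classes at once.

\subsection{Main results}
We work over $\bC$. A \emph{CY manifold} is a connected smooth projective variety with trivial canonical bundle and $H^2(\cO)=0$. This includes all Calabi--Yau manifolds of holonomy $\mathrm{SU}(n)$ with $n\geq3$.

A \emph{degeneration} is a smooth projective family of $n$-dimensional CY manifolds over a punctured algebraic curve. Let $N$ be the logarithm of the unipotent part of the local monodromy on $H^n$. The degeneration is \emph{maximal} if $N^n\neq0$. It is \emph{essentially semistable} if it has an snc model whose essential components have multiplicity one (Definition \ref{d:ss}). Every semistable degeneration has this property, and no condition is imposed on the canonical class of the model. The \emph{index} of a degeneration is the least order of a ramified base change that makes it essentially semistable. It is finite by semistable reduction.

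\subsubsection{Families over a curve}

\begin{thm}\label{t:shaf}
Fix a smooth connected curve $U$ with smooth compactification $\overline U$, and positive integers $n,\rho,e$. Consider the smooth projective families of $n$-dimensional CY manifolds over dense open subsets of $U$ such that
\begin{enumerate}
\item the Picard--Fuchs equation of a relative holomorphic $n$-form has order at most $\rho$ and trivial local monodromy at every point of $U$, and
\item at some point of $\overline U\setminus U$, the family is a maximal degeneration of index at most $e$.
\end{enumerate}
The generic fibers of these families fall into finitely many isomorphism classes over $\overline{\bC(U)}$.
\end{thm}

Condition (1) holds if the family is smooth over $U$ and $b_n\leq\rho$. The other Betti numbers are unrestricted, and the conclusion concerns unpolarized varieties.

For example, take $U=\mathbb P^1\setminus\{0,1,\infty\}$ and threefolds with $h^{2,1}=1$. Doran and Morgan \cite{DM06} classified the integral variations of Hodge structure of mirror type in this setting and studied their geometric realizations. Theorem \ref{t:shaf} shows that, for each index, there are only finitely many realizations up to twists.

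\subsubsection{CY degenerations}
The \emph{Yukawa coupling} of a maximal degeneration is the positive rational number
\[
\kappa:=\min\Big\{\Big|\int_{X_t}\alpha\cup N^n\alpha\Big|\ :\ \alpha\in H^n(X_t,\bZ),\ N^n\alpha\neq0\Big\}.
\]
For the mirror quintic, $\kappa=5$. Mirror symmetry predicts that $\kappa$ is the degree of a polarization on the mirror. The next theorem shows that it also controls a polarization on the manifold itself.

\begin{thm}\label{t:degree}
For all positive integers $n$ and $\kappa_0$, there exists an integer $D(n,\kappa_0)$ with the following property. If an essentially semistable maximal degeneration of $n$-dimensional CY manifolds has $\kappa\leq\kappa_0$, then its geometric generic fiber has an ample line bundle $L$ with $(L^n)\leq D(n,\kappa_0)$.
\end{thm}

\begin{cor}\label{c:yau}
Let $\mathcal C$ be a set of deformation classes of $n$-dimensional CY manifolds, each of which admits a maximal degeneration. Then $\mathcal C$ is finite if and only if there exists $\kappa_0$ such that every class in $\mathcal C$ admits a semistable maximal degeneration with $\kappa\leq\kappa_0$.
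\end{cor}

\subsection{Sketch of proof}
Fix an integer $k$ depending only on $n$. Let $v_0,\dots,v_r$ be all points of the skeleton with denominator dividing $k$, and let $X_o$ be the central fiber of their multi-degeneration.

Each component $Z$ of $X_o$ determines a convex polytope $Q_Z$ and an injection of $Q_Z$ into the skeleton. This injection preserves denominators, and its image contains every $v_i$. Counting lattice points shows that $Q_Z$ has dimension $n$ and bounded volume. Hence $Z$ is toric and its lattice belongs to a finite list. To bound its fan, we compare $X_o$ with a finer multi-degeneration using a valuatively independent basis.
\medskip

These data do not yet control the line bundles on $X_o$, since an invariant curve in the normalization could cover its image with large degree. We use nearby cycles to show that this degree divides the homology class of a vanishing torus, and is therefore at most $\kappa$. The weights of an ample line bundle on $X_o$ then satisfy one of finitely many systems of linear equations and inequalities. A small integral solution gives the desired polarization.

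Theorem \ref{t:shaf} follows by combining this construction with the finiteness theorem of Deligne \cite{Del87} and the algebraicity of Hodge loci \cite{CDK95}.

\subsection{Relation to Yau's question}
We do not answer Yau's question, even for manifolds with a maximal degeneration. Corollary \ref{c:yau} reduces that case to bounding one monodromy invariant, and we prove such a bound only under the hypotheses of Theorem \ref{t:shaf}.

Several ingredients have earlier origins. Multi-degenerations come from K-stability; see \cite{BL26} for their history and \cite{Liu26} for another use of their central fibers. The interpretation of a polarization as a choice of lengths in a complex of polytopes is part of the Gross--Siebert program \cite{GS06}. Our gluing of line bundles follows the approach of Alexeev \cite{Ale02}. For K3 surfaces, the relation between $N^2$ and the number of triple points was studied by Friedman and Scattone \cite{FS86}.
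\medskip

\noindent{\bf Structure of the paper.}
Section \ref{s:prelim} collects facts on skeletons, vanishing tori, and lattice points. In Section \ref{s:multi}, we construct the polytopes $Q_Z$. In Section \ref{s:central}, we bound the combinatorics of $X_o$. Theorems \ref{t:degree} and \ref{t:shaf} are proved in Sections \ref{s:pol} and \ref{s:shaf}, respectively.

\section{Preliminaries}\label{s:prelim}

Let $R$ be the local ring of a smooth complex curve at a closed point, with uniformizer $t$ and fraction field $K$. Let $X$ be the generic fiber of a degeneration at that point, $F:=K(X)$, and $\Omega$ a nowhere vanishing $n$-form on $X$. For topological arguments, we spread out over the curve and write $X_t$ for a nearby complex fiber.

\subsection{Skeleton}
Let $\omega$ be a nonzero rational form of top degree on a complex variety. For a quasi-monomial valuation $v$ of its function field, write $A_\omega(v)$ for the log discrepancy with respect to $(Y,-\operatorname{div}\omega)$, where $Y$ is any smooth proper model. We use the following standard facts. Restrictions of quasi-monomial valuations to subfields are quasi-monomial. The number $A_\omega(v)$ is unchanged under a finite field extension. It is also unchanged when $\omega$ is replaced by $\omega\wedge d\log x$ and $v$ by a Gauss extension
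\[
\textstyle\sum_j f_jx^j\longmapsto\min_j\{v(f_j)+ja\},\qquad a\in\bR.
\]

Now set $\omega:=\Omega\wedge d\log t$. Let $Y$ be a regular projective model of $X$ over $R$ whose special fiber $Y_0=\sum b_iE_i$ has snc support. A component $E_i$ is \emph{essential} if it minimizes $A_\omega(\operatorname{ord}_{E_i})/b_i$.

\begin{defn}\label{d:ss}
The degeneration is \emph{essentially semistable} if $Y$ can be chosen so that $b_i=1$ for every essential component.
\end{defn}

From now until the end of Section \ref{s:pol}, the degeneration is maximal and essentially semistable, and $Y$ is such a model. We multiply $\Omega$ by a power of $t$ so that the above minimum is zero.

The \emph{essential skeleton} $\Sk$ consists of the quasi-monomial valuations of $F$ that extend the valuation of $K$ with $v(t)=1$ and satisfy $A_\omega(v)=0$. It is the subcomplex of the dual complex of $Y_0$ spanned by the essential components \cite{MN15}, and agrees with the skeleton used in \cite{BL26}. By \cite[Section 4.1]{NX16}, it has pure dimension $n$. Let $V$ be its number of $n$-simplices, and set
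\[
\Sk[j]:=\{v\in\Sk\mid v(F^\times)\subset\tfrac1j\bZ\},\qquad E(j):=\#\Sk[j].
\]
These are the points with barycentric coordinates in $\frac1j\bZ$. Therefore
\begin{equation}\label{e:count}
V\binom{j-1}{n}\leq E(j)\leq V\binom{j+n}{n}.
\end{equation}

\begin{lem}\label{l:extend}
Every $v\in\Sk$ has a unique extension to $F(t^{1/k})$, given by
\[
\textstyle v\big(\sum_{j=0}^{k-1}f_jt^{j/k}\big)=\min_j\{v(f_j)+j/k\}.
\]
\end{lem}

\begin{proof}
The associated graded ring of the local ring of $Y$ at the center of $v$ is a polynomial ring over a field. The initial form of $t$ is a nonconstant squarefree monomial, up to a scalar. By Eisenstein's criterion, adjoining its $k$-th root gives a domain of degree $k$. Thus the formula defines a valuation, and the fundamental inequality for extensions of valuations shows that there is no other extension.
\end{proof}

\subsection{Vanishing tori}
An $n$-simplex $\sigma$ of $\Sk$ corresponds to a point of $Y$ with local coordinates satisfying $t=z_0\cdots z_n$. Fixing the absolute values $|z_i|$ defines a real $n$-torus $\gamma_\sigma\subset X_t$. Let $d_\sigma\geq0$ generate the subgroup
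\[
\{\langle\alpha,\gamma_\sigma\rangle\mid\alpha\in H^n(X_t,\bZ)\}\subset\bZ.
\]

The weight $2n$ part of the limit mixed Hodge structure on $H^n$ has type $(n,n)$. Since $h^{n,0}=1$, the operator $N^n$ has rank one. Hence there is a surjection $\ell:H^n(X_t,\bZ)\to\bZ$ with
\begin{equation}\label{e:ell}
\int_{X_t}\alpha\cup N^n\beta=\pm\kappa\,\ell(\alpha)\ell(\beta).
\end{equation}

\begin{lem}\label{l:kappa}
We have $d_\sigma\geq1$ for every $n$-simplex $\sigma$ of $\Sk$, and $\sum_\sigma d_\sigma^2\leq\kappa$. In particular, $1\leq V\leq\kappa$ and $d_\sigma\leq\kappa$. Furthermore, $\ell([\Omega_t])\neq0$ for small $t\neq0$.
\end{lem}

\begin{proof}
First suppose that $Y_0$ is reduced. The Picard--Lefschetz formula for a semistable degeneration gives
\[
\int_{X_t}\alpha\cup N^n\alpha=\pm\sum_\tau\langle\alpha,\gamma_\tau\rangle^2,
\]
where $\tau$ runs over all $n$-simplices of the dual complex \cite{Cle69,Ste76}. Indeed, in the weight spectral sequence, $\mathrm{gr}^W_{2n}H^n$ and $W_0H^n$ are dual to each other as a subspace and a quotient of $\bigoplus_\tau\bQ$, and $N^n$ is induced by the identity of this sum. Comparing with \eqref{e:ell}, each $\langle\,\cdot\,,\gamma_\tau\rangle$ vanishes on $\ker\ell$. It therefore equals $\pm d_\tau\ell$, and $\kappa=\sum_\tau d_\tau^2$.

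In general, perform semistable reduction by a base change of order $b$ and a toroidal subdivision \cite{KKMS}. This multiplies $\kappa$ by $b^n$. It replaces each $n$-simplex $\sigma$ of $\Sk$ by $b^n$ simplices whose tori are homologous to $\pm\gamma_\sigma$. The inequality follows.

Finally, at the point corresponding to $\sigma$, the form $\omega$ is a unit times $\bigwedge_i d\log z_i$. Thus $\int_{\gamma_\sigma}\Omega_t$ has a nonzero limit, which proves the remaining statements.
\end{proof}

\subsection{Lattice points}

\begin{lem}\label{l:lattice}
Let $d\leq n$, and let $P\subset\bR^d$ be a compact convex set containing a $d$-dimensional lattice simplex. For every integer $p\geq1$,
\[
\#\big(P\cap\tfrac1{np}\bZ^d\big)\leq p^d\,\#\big(P\cap\tfrac1{2n}\bZ^d\big).
\]
\end{lem}

\begin{proof}
We may assume that the simplex has vertices $0,u_1,\dots,u_d$. Let $\Pi:=\sum_i[0,1)u_i$, and let $I$ be the index of $\sum_i\bZ u_i$ in $\bZ^d$. Then $\frac1n\Pi\subset P$. Count the pairs $(y,z)$ with
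\[
y\in P\cap\tfrac1{np}\bZ^d,\qquad z\in\tfrac1{2n}\bZ^d\cap\big(\tfrac12y+\tfrac1{2n}\Pi\big).
\]
By convexity, $z\in P$. Each $y$ occurs in exactly $I$ pairs. Each $z$ occurs in at most $p^dI$ pairs, since $y\in2z-\frac1n\Pi$.
\end{proof}

\section{Multi-degenerations}\label{s:multi}

In this section, we recall the family constructed in \cite{BL26} and show that each component of its central fiber gives a convex polytope in the skeleton.

\subsection{Construction}
Fix an ample divisor $H$ on $X$ and an integer $k\geq1$. Write
\[
W_m:=H^0(X,mH)\subset F,\qquad \Sk[k]=\{v_0,\dots,v_r\},\qquad \bv(f):=(v_0(f),\dots,v_r(f)).
\]
Let
\[
S:=\Spec R[x_0,\dots,x_r]/\big((x_0\cdots x_r)^k-t\big).
\]
The $x_i$ form a regular system of parameters at the point $o\in S$ where they vanish. The groups
\[
\bT:=\{g\in\bG_m^{r+1}\mid g_0\cdots g_r=1\}\subset G:=\{g\in\bG_m^{r+1}\mid(g_0\cdots g_r)^k=1\}
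\]
act on $S$ by scaling. The character group of $\bT$ is $M:=\bZ^{r+1}/\bZ\one$, where $\one=(1,\dots,1)$.

Let $S^\circ\subset S$ be the locus $t\neq0$. Define $A_m\subset W_m\otimes_K\cO(S^\circ)$ to be the span of the elements
\[
s\,x^{-\beta},\qquad s\in W_m,\quad\beta\in\bZ^{r+1},\quad kv_i(s)\geq\beta_i\ \text{ for all }i.
\]
Set $A:=\bigoplus_{m\geq0}A_m$ and $\cX:=\Proj A$, and let $X_o$ be the fiber of $\cX\to S$ over $o$. The family is $G$-equivariant and equals $X\times_KS^\circ$ over $S^\circ$. Thus
\[
\bC(\cX)=F(t^{1/k})(x_1,\dots,x_r),\qquad\bC(\cX)^G=F.
\]
We write $\cX_\Delta$ for the pullback to $R[t^{1/(k(r+1))}]$ obtained by setting every $x_i$ equal to $\tau:=t^{1/(k(r+1))}$. It is a one-parameter model with special fiber $X_o$.

\begin{prop}\label{p:BL}
The following hold.
\begin{enumerate}
\item The scheme $\cX$ is normal, and is flat and projective over $S$.
\item The fiber $X_o$ is reduced, $S_2$, and at worst nodal in codimension one, and $H^2(X_o,\cO_{X_o})=0$.
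\item The divisor $(x_i=0)$ on $\cX$ is prime, and its valuation restricts to $kv_i$ on $F$.
\item The form $\Omega$ generates $\omega_{\cX/S}$ wherever the fiber is smooth or nodal.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K':=K(t^{1/k})$. Let $P$ be the projective cone over $(X_{K'},H)$ and $B$ its divisor at infinity. Then $(P,B)$ is an lc boundary polarized CY pair, with log volume form $\Omega\wedge d\log u$ for a fiber coordinate $u$. As in the proof of \cite[Proposition 5.11]{BL26}, the Gauss extensions
\[
\textstyle\widehat v_i\big(\sum_m s_mu^m\big):=\min_m kv_i(s_m)
\]
are divisorial points of its skeleton. They are integer valued and take the value one on $t^{1/k}$. By \cite[Proposition 5.3]{BL26}, each is the valuation of the integral special fiber of a boundary polarized model.

Given these models, \cite[Theorem 5.8 and Corollary 5.9]{BL26} provide a flat projective family of slc pairs $(\mathcal P,\mathcal B)\to S$, with $\mathcal B$ relatively ample, such that $H^0(\mathcal P,m\mathcal B)$ is the multigraded Rees module of the $\widehat v_i$. By Lemma \ref{l:extend}, this module is $\bigoplus_{j\leq m}A_j$. Hence $\Spec A=\mathcal P\setminus\mathcal B$ is normal, and is flat and of finite type over $S$ with slc fibers. This proves (1).

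Let $s$ be a homogeneous element of degree $m>0$ on the fiber of $\Spec A$ over $o$. The action map $(s=1)\times\bG_m\to(s\neq0)$ is \'etale and surjective, so $(s=1)$ is slc. The corresponding chart of $X_o$ is its quotient by $\mu_m$. Thus $X_o$ is reduced, $S_2$, and at worst nodal in codimension one. It is also Du Bois, because slc singularities are Du Bois \cite[Chapter 6]{Kol13} and this property passes to finite quotients \cite{Kov99}. The numbers $h^j(\cO)$ are locally constant near a Du Bois fiber of a flat projective family \cite{KK10}. Applying this to $\cX_\Delta$ proves (2).

After inverting all $x_j$ with $j\neq i$, the algebra $A$ is a Laurent polynomial ring over
\[
\textstyle\bigoplus_m\{s\in W_m\otimes_KK'\mid v_i(s)\geq0\}.
\]
The ideal generated by $t^{1/k}$ in the latter ring is the prime ideal defined by $v_i>0$. Together with flatness, this gives (3). Since $A_\omega(v_i)=0$, the form $\Omega$ has no zero or pole along any prime divisor of $\cX$. It therefore generates $\omega_{\cX/S}$ wherever that sheaf is invertible, which proves (4).
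\end{proof}

We also use valuative independence in the following form \cite[Proposition 5.11 and Lemma 6.8]{BL26}. For any finite set of divisorial points of $\Sk$, each $W_m$ has a $K$-basis $(\theta_j)$ such that
\begin{equation}\label{e:vi}
\textstyle v\big(\sum_jc_j\theta_j\big)=\min_jv(c_j\theta_j)
\end{equation}
for all $c_j\in K$ and all $v$ in that set. If the set contains $\Sk[k]$, then the definition of $A_m$ shows that the elements $\theta_jx^{-k\bv(\theta_j)}$ form an $\cO(S)$-basis of $A_m$.

\subsection{Polytopes in the skeleton}
Let $Z$ be an irreducible component of $X_o$ with generic point $\eta$. The morphism $\cX\to S$ is smooth at $\eta$, so $x_0,\dots,x_r$ form a regular system of parameters there. For a point $a$ of the simplex
\[
\Sigma:=\{a\in\bR_{\geq0}^{r+1}\mid a_0+\dots+a_r=1/k\},
\]
let $\widetilde w_{Z,a}$ be the monomial valuation at $\eta$ with weights $a$. Write $w_{Z,a}$ for its restriction to $F$.

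\begin{lem}\label{l:distinct}
We have $w_{Z,a}\in\Sk$. For fixed $a$ in the interior of $\Sigma$, the map $Z\mapsto w_{Z,a}$ is injective. The group $G$ preserves every component $Z$.
\end{lem}

\begin{proof}
The connected group $\bT$ preserves $Z$ and scales the $x_i$, so it fixes $\widetilde w_{Z,a}$. Hence this valuation is the Gauss extension of its restriction to $F(t^{1/k})$, with weights $a_1,\dots,a_r$. By Proposition \ref{p:BL}.4, it has log discrepancy zero for $\Omega\wedge\bigwedge_{i=0}^rd\log x_i$. Up to a constant, this form is $\omega\wedge\bigwedge_{i=1}^rd\log x_i$. Therefore $A_\omega(w_{Z,a})=0$. As $w_{Z,a}(t)=1$, the first statement follows.

By Lemma \ref{l:extend}, the pair $(w_{Z,a},a)$ determines $\widetilde w_{Z,a}$. If $a$ is interior, the center of the latter valuation is $\eta$, so the pair determines $Z$. Finally, $g\in G$ carries $\widetilde w_{Z,a}$ to $\widetilde w_{gZ,a}$ and acts trivially on $F$. Thus $gZ=Z$.
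\end{proof}

Define a lattice containing $k\one$ by
\[
\Lambda_Z:=\{\beta\in\bZ^{r+1}\mid F\cap x^\beta\cO_{\cX,\eta}^\times\neq\emptyset\}.
\]
A $G$-semi-invariant rational function on $Z$ is a quotient of two semi-invariant regular functions on an invariant affine chart. Both lift to the corresponding chart of $\cX$, since $G$ is diagonalizable. It follows that $\Lambda_Z$ is the preimage in $\bZ^{r+1}$ of the group of $G$-weights of such functions. Its image $M_Z\subset M$ is the group of $\bT$-weights, so $\rk M_Z$ is the dimension of a general orbit in $Z$.

The kernel of $\Lambda_Z\to M_Z$ is $\bZ k\one$. Indeed, if $j\one\in\Lambda_Z$, then some $f\in F$ has $v_i(f)=j/k$ for all $i$. Choosing $v_i\in\Sk[1]$ shows that $k$ divides $j$.

Let $Q_Z$ be the image of $\Sigma$ under restriction of linear forms to $\Lambda_Z$. It is a polytope of full dimension $\rk M_Z$ in the affine space
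\[
\{q\in\Hom(\Lambda_Z,\bR)\mid q(k\one)=1\}.
\]
For a subset $P$ of this space, write $P[j]:=\{q\in P\mid q(\Lambda_Z)\subset\frac1j\bZ\}$.

\begin{prop}\label{p:polytope}
The map $a\mapsto w_{Z,a}$ factors through an injection
\[
\Psi_Z:Q_Z\longrightarrow\Sk.
\]
The value group of $\Psi_Z(q)$ is $q(\Lambda_Z)$, and the $i$-th vertex of $\Sigma$ maps to $v_i$. In particular, $\#Q_Z[j]\leq E(j)$ for every $j$, with equality when $j$ divides $k$.
\end{prop}

\begin{proof}
Let $f\in F^\times$. On an invariant affine chart containing $\eta$, the ideal of denominators of $f$ is $G$-stable. Thus $f=g/h$, where $g$ and $h$ are regular semi-invariants of the same weight. Let $B_g$ and $B_h$ be the sets of vertices of their Newton polyhedra at $\eta$. Then
\begin{equation}\label{e:newton}
w_{Z,a}(f)=\min_{\beta\in B_g}\langle a,\beta\rangle-\min_{\beta\in B_h}\langle a,\beta\rangle.
\end{equation}

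For $\beta\in B_g$, choose $a$ with $\bQ$-linearly independent coordinates at which $\beta$ gives the first minimum. The valuation $\widetilde w_{Z,a}$ is $G$-invariant and has residue field $\bC(Z)$. The residue of $gx^{-\beta}$ is therefore a nonzero semi-invariant function on $Z$. The same applies to $h$. Hence $B_g\cup B_h$ lies in one coset of $\Lambda_Z$. By \eqref{e:newton}, the number $w_{Z,a}(f)$ depends only on $q=a|_{\Lambda_Z}$ and belongs to $q(\Lambda_Z)$.

Conversely, for $\beta\in\Lambda_Z$, choose $f_\beta\in F\cap x^\beta\cO_{\cX,\eta}^\times$. Then $w_{Z,a}(f_\beta)=q(\beta)$ for every $a$. This proves injectivity and identifies the value group. The statement about vertices is Proposition \ref{p:BL}.3.
\end{proof}

\section{The central fiber}\label{s:central}

We now bound the combinatorics of $X_o$ independently of $H$. Theorem \ref{t:degree} is trivial for elliptic curves, so we assume $n\geq2$ in this section and the next.

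\subsection{Components}

\begin{prop}\label{p:toric}
Suppose that $k$ is divisible by $k(n):=(2n\cdot8^n)^n$. Then every component $Z$ of $X_o$ has a dense $\bT$-orbit. The integer $r$, the number of components, and the sublattices $\Lambda_Z\subset\bZ^{r+1}$ belong to finite sets depending only on $n$, $k$, and an upper bound for $V$.
\end{prop}

\begin{proof}
Set $c:=8^n$ and $k_i:=(2nc)^i$ for $0\leq i\leq n$. Let $P_i$ be the convex hull of $Q_Z[k_i]$. These are nonempty nested polytopes.

Suppose that $\dim Q_Z<n$. Then $\dim P_i=\dim P_{i+1}$ for some $i<n$. Apply Lemma \ref{l:lattice} to $P_{i+1}$ in its affine span, with $p=2c$ and the lattice of points of denominator $k_i$. With $j:=2nk_i$, Proposition \ref{p:polytope} gives
\[
E(cj)=\#P_{i+1}[cj]\leq(2c)^{n-1}\#P_{i+1}[j]\leq(2c)^{n-1}E(j).
\]
As $j\geq2n$, \eqref{e:count} implies that $E(cj)\geq V(cj/2)^n/n!$ and $E(j)\leq V(2j)^n/n!$. Therefore $c\leq2^{3n-1}$, a contradiction. Thus $\rk M_Z=n$, and $Z$ has a dense orbit.

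Next, $r+1=E(k)$. If $a$ is the barycenter of $\Sigma$, then $w_{Z,a}\in\Sk[k(r+1)]$. By Lemma \ref{l:distinct}, there are at most $E(k(r+1))$ components.

Letting $j\to\infty$ in the inequality $\#Q_Z[j]\leq E(j)$ gives $\operatorname{vol}(Q_Z)\leq V/n!$. There are only finitely many $n$-dimensional lattice polytopes of bounded volume, up to integral affine equivalence \cite{LZ91}. Apply this to $kQ_Z$, taking a point of $Q_Z[1]$ as origin. We obtain finitely many possibilities for $Q_Z$, together with the images $q_0,\dots,q_r\in Q_Z[k]$ of the vertices of $\Sigma$. These data determine the sublattice $\Lambda_Z$: it is the group of integral affine functions on $Q_Z$, embedded by $\beta\mapsto(kq_i(\beta))_i$.
\end{proof}

From now on, fix $k=k(n)$ and assume $\kappa\leq\kappa_0$. We call a datum \emph{bounded} if it belongs to a finite set depending only on $n$ and $\kappa_0$. By Lemma \ref{l:kappa}, the data in Proposition \ref{p:toric} are bounded.

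Write $O_Z$ for the dense orbit in $Z$ and $\overline Z$ for the normalization of $Z$. Then $\overline Z$ is a projective toric variety with character lattice $M_Z$. Since $Z$ is covered by invariant affine charts, $\overline Z\to Z$ induces a bijection on orbits \cite[Section 3.A]{CLS}. For any orbit $O\subset X_o$, let $M_O\subset M$ be its character lattice.

\subsection{Fans}

\begin{lem}\label{l:two}
Every invariant prime divisor $D\subset X_o$ lies on exactly two components.
\end{lem}

\begin{proof}
Since $X_o$ is at worst nodal in codimension one, $D$ lies on at most two components. Suppose that it lies on just one component $Z$. The restriction of $\Omega$ to $O_Z$ is nonzero and invariant. It therefore has a simple pole, with nonzero translation invariant residue, along the unique toric divisor $\overline D\subset\overline Z$ over $D$.

By Proposition \ref{p:BL}.4, $X_o$ cannot be smooth at the generic point of $D$. Thus it is nodal there, and $\overline D\to D$ has degree two. This map is equivariant, so its involution is a translation and preserves the residue. But a section of the dualizing sheaf has opposite residues on the two branches of a node. This is a contradiction.
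\end{proof}

\begin{prop}\label{p:fans}
The fans of the $\overline Z$ are bounded. In particular, the number of orbits in $X_o$ is bounded.
\end{prop}

\begin{proof}
Let $D$ be an invariant prime divisor, and let $M_D$ be the character lattice of its dense orbit. It suffices to show that the subspace $M_D\otimes\bQ\subset M\otimes\bQ$ is bounded. Indeed, together with $M_Z$ it determines the corresponding ray up to sign, and a finite set of rays supports only finitely many fans.

Let $Z_1,Z_2$ be the components containing $D$. Let $w_1,w_2$ be their valuations at the barycenter of $\Sigma$. These are distinct points of $\Sk[k']$, where $k':=k(r+1)$. Form the multi-degeneration associated to $H$ and $\Sk[k']$, and mark its data with a prime. Proposition \ref{p:toric} applies to it, so its lattices $\Lambda_{Z'}$ are bounded and have rank $n+1$.

For each $m\geq1$, choose a basis of $W_m$ satisfying \eqref{e:vi} on $\Sk[k']$. For a basis element $\theta$, put
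\[
\widetilde\theta:=\theta x^{-k\bv(\theta)}\in A_m,\qquad\widetilde\theta':=\theta (x')^{-k'\bv'(\theta)}\in A'_m.
\]
The elements $\widetilde\theta$ span the homogeneous coordinate ring of $D$. Hence the vectors $\bv(\theta)/m$ modulo $\bR\one$, for which $\widetilde\theta|_D\neq0$, are dense in an $(n-1)$-dimensional polytope parallel to $M_D$. Each $\widetilde\theta'$ is a member of a free basis, and the central fiber of $\Spec A'$ is reduced. Thus $\widetilde\theta'$ is nonzero on some component of $X'_o$. As there are finitely many components, we can choose $Z'$ so that the above vectors with $\widetilde\theta'|_{Z'}\neq0$ still affinely span the polytope.

Take two such basis elements $\theta_1,\theta_2$, of degrees $m_1,m_2$, and set $f:=\theta_1^{m_2}/\theta_2^{m_1}$. The classes of the resulting vectors $\bv(f)$ span $M_D\otimes\bQ$. The function $f(x')^{-k'\bv'(f)}$ is a unit at the generic point of $Z'$, so $k'\bv'(f)\in\Lambda_{Z'}$. The function $fx^{-k\bv(f)}$ is a unit at the generic points of both $Z_1$ and $Z_2$, so $w_1(f)=w_2(f)$. Therefore $\bv'(f)$ belongs to the bounded subspace
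\[
J:=\{\beta\in\Lambda_{Z'}\otimes\bQ\mid\beta_{w_1}=\beta_{w_2}\}\subset\bQ^{\Sk[k']}.
\]

Since $w_1\neq w_2$, Proposition \ref{p:polytope} shows that these two coordinate functions differ on $\Lambda_{Z'}$. Thus $\dim J=n$. As $\one\in J$, the projection of $J$ to $\bQ^{\Sk[k]}/\bQ\one$ has dimension at most $n-1$. It contains $M_D\otimes\bQ$, and hence equals it.
\end{proof}

\subsection{One-dimensional orbits}
It remains to control the lattices $M_O$ of one-dimensional orbits, which need not be saturated in $M_Z$.

Let $\psi$ be the nearby cycle complex of $\cX_\Delta$ with integer coefficients. Then $H^n(X_t,\bZ)=\mathbb H^n(X_o,\psi)$. The family is smooth along $O_Z$, so $\psi|_{O_Z}=\bZ$. Restriction gives a homomorphism
\[
H^n(X_t,\bZ)\longrightarrow H^n(O_Z,\bZ)\cong\bZ,\qquad\alpha\longmapsto\alpha_Z.
\]
It evaluates $\alpha$ on a lift of a compact torus in $O_Z$ to the nearby fiber.

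\begin{lem}\label{l:torus}
The image of $\alpha\mapsto\alpha_Z$ is $d_\sigma\bZ$ for some $n$-simplex $\sigma$ of $\Sk$.
\end{lem}

\begin{proof}
Choose $a\in\Sigma$ with $\bQ$-linearly independent coordinates, and put $w:=w_{Z,a}$. Its value group is isomorphic to $\Lambda_Z$ and has rank $n+1$. Thus $w$ lies in the interior of an $n$-simplex $\sigma$. In the corresponding coordinates $t=z_0\cdots z_n$, the numbers $c_i:=w(z_i)$ form a basis of the value group. Let $T:=\{\phi\in(S^1)^{n+1}\mid\prod\phi_i=1\}$. For small $\varepsilon>0$, the torus $\gamma_\sigma$ is represented by
\[
\gamma_\varepsilon:T\longrightarrow X_\varepsilon,\qquad z_i=\varepsilon^{c_i}\phi_i.
\]
Each $f\in F^\times$ has a unique leading monomial $c_fz^{\mu(f)}$ for $w$, and
\[
f(\gamma_\varepsilon(\phi))=\varepsilon^{w(f)}\big(c_f\phi^{\mu(f)}+o(1)\big)
\]
uniformly in $\phi$. In particular, these tori eventually avoid any given divisor of $X$.

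Regard $X_\varepsilon$ as the fiber of $\cX$ over $(\varepsilon^{a_0},\dots,\varepsilon^{a_r})$. Work in an invariant affine chart containing the generic point of $Z$. A regular $G$-semi-invariant on this chart has the form $h=fx^{-\beta}$ with $f\in F$. We have $w(f)\geq\langle a,\beta\rangle$, with equality exactly when $h|_Z\neq0$. Thus $h\circ\gamma_\varepsilon$ tends to $c_f\phi^{\mu(f)}$ in the latter case, and to zero otherwise.

It follows that $\gamma_\varepsilon$ converges uniformly to a map $\gamma_0:T\to O_Z$, which is a translate of a homomorphism. The induced map on characters is an isomorphism, because both character groups are identified with $w(F^\times)/\bZ$. Hence $\gamma_0$ generates $H_n(O_Z,\bZ)$.

Since $\cX\to S$ is smooth along $O_Z$, the map $\gamma_0$ lifts to all nearby fibers, uniquely up to homotopy among nearby maps. The complement of $(x_0\cdots x_r=0)$ in a small polydisc is connected. Therefore the lift to a smooth fiber of $\cX_\Delta$ is a parallel transport of $\gamma_\sigma$, and has the same group of integral periods.
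\end{proof}

\begin{prop}\label{p:edge}
Let $O\subset Z$ be a one-dimensional orbit, let $\overline O\subset\overline Z$ be the orbit above it, and let $m$ be the degree of $\overline O\to O$. Then $m\leq\kappa$. Consequently, $M_O$ is bounded.
\end{prop}

\begin{proof}
By Lemmas \ref{l:kappa} and \ref{l:torus}, it suffices to show that $m$ divides $\alpha_Z$ for every $\alpha\in H^n(X_t,\bZ)$. The last assertion then follows from Proposition \ref{p:fans}, since $M_O$ has index $m$ in the character lattice of $\overline O$.
\medskip

\emph{Step 1: We express $\alpha_Z$ as a sum over branches.}
Let $\nu$ be the normalization map of $X_o$, and let $\iota$ be the inclusion of the union of the dense orbits. There is a natural map $\psi\to R\iota_*\bZ$.

The complex $\psi$ is constructible, and its $j$-th cohomology sheaf is supported in dimension at most $n-j$; see \cite{Dim04}. Choose a circle $C=\{|z|=c\}\subset O\cong\bC^\times$ that avoids a suitable finite set. Along $C$, these sheaves are then locally constant and vanish for $j\geq n$. Hence
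\[
\mathbb H^n(C,\psi)=H^1(C,\mathcal H^{n-1}\psi).
\]
Fix $y\in C$. The right side is the group of monodromy coinvariants of the stalk $\mathcal H:=(\mathcal H^{n-1}\psi)_y$. Choose $h\in\mathcal H$ representing $\alpha|_C$.

Near each orbit above $O$, the normalization is the product of that orbit with an affine toric variety of dimension $n-1$. Thus each $b\in\nu^{-1}(y)$ has arbitrarily small neighborhoods whose intersections with the dense orbit are homotopy equivalent to $(S^1)^{n-1}$. It follows that $R^j\iota_*\bZ$ vanishes on $O$ for $j\geq n$, and that
\[
(R^{n-1}\iota_*\bZ)|_O\cong(\nu_*\bZ)|_O.
\]
We obtain a homomorphism $\ell_b:\mathcal H\to\bZ$ for every $b\in\nu^{-1}(y)$. If $\overline C\subset\overline O$ is the preimage of $C$, the product decomposition identifies $H^n(O_Z,\bZ)$ with $H^1(\overline C,\bZ)$. Therefore, with suitable orientations,
\begin{equation}\label{e:branches}
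\alpha_Z=\sum_{b\in\overline O\cap\nu^{-1}(y)}\ell_b(h).
\end{equation}
The monodromy along $C$ cyclically permutes the $m$ homomorphisms in this sum.
\medskip

\emph{Step 2: We show that all $\ell_b$ agree up to sign.}
Since $X_o$ is $S_2$, its analytic germ at $y$ is connected in codimension one. It is enough to compare branches $b,b'$ that meet along a branch of an invariant prime divisor $D$.

There is a dense Zariski open set $D^\circ\subset D$ along which $\cX_\Delta$ is analytically the product of a smooth germ with $uv=\tau^c$, for some integer $c\geq1$. There, $\psi$ has cohomology only in degrees zero and one. The sheaf $\mathcal H^1\psi$ has rank one, and its two maps to $\bZ$ given by the circles in the $u$-branch and the $v$-branch are opposite.

Let $T_O$ be the maximal compact subgroup of the identity component of the stabilizer of $O$. Its orbits in the dense orbit of $D$ are real $(n-2)$-tori. We claim that such a torus $T'$ can be chosen inside $D^\circ$, in the given branch, and arbitrarily close to $y$. Indeed, the normalization of this branch is a product of a disc with a toric germ of dimension $n-2$. Choose a general point of the disc. On the resulting slice, the complement of $D^\circ$ in the dense orbit lies in the zero set of a nonzero Laurent polynomial. Far along a general ray in the interior of the defining cone, one monomial dominates the sum of the others. The corresponding compact orbits prove the claim.

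Any element of $\mathcal H$ restricts, for $T'$ close enough to $y$, to
\[
\mathbb H^{n-1}(T',\psi)=H^{n-2}(T',\mathcal H^1\psi).
\]
The $(n-1)$-tori that define $\ell_b$ and $\ell_{b'}$ are the small circle bundles over $T'$ in the two branches. Thus their values are obtained by applying the two opposite maps $\mathcal H^1\psi\to\bZ$ and integrating over $T'$. This gives $\ell_b=\pm\ell_{b'}$.
\medskip

\emph{Step 3: We conclude.}
Fix $b$ occurring in \eqref{e:branches}. If $\ell_b=0$, then the sum vanishes. Otherwise, the monodromy sends $\ell_b$ to $\ell_b$ or $-\ell_b$. In the first case, $\alpha_Z=m\ell_b(h)$. In the second, $m$ is even and the terms cancel in pairs. In every case, $m$ divides $\alpha_Z$.
\end{proof}

\section{Polarizations}\label{s:pol}

In this section, we construct a small polarization on $X_o$ and deform it to the generic fiber.

\begin{prop}\label{p:small}
There exists an ample line bundle $\cL$ on $X_o$ such that $(\cL^n)$ is bounded.
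\end{prop}

\begin{proof}
\emph{Step 1: We choose the weights.}
The closure of a one-dimensional orbit $O$ contains two distinct fixed points $p(O)$ and $p'(O)$. Let $u_O$ be the generator of $M_O$ whose character tends to zero at $p(O)$. Consider the system
\begin{equation}\label{e:system}
\chi_{p'(O)}-\chi_{p(O)}=\lambda_Ou_O,\qquad\lambda_O>0,
\end{equation}
with one unknown $\chi_p\in M\otimes\bQ$ for each fixed point and one unknown $\lambda_O\in\bQ$ for each one-dimensional orbit.

This system has a solution: take the weights of local semi-invariant generators of a sufficiently divisible ample sheaf $\cO_{X_o}(m)$. After scaling, it has a solution with $\chi_p\in M$ and $\lambda_O\in\bZ$. By Propositions \ref{p:fans} and \ref{p:edge}, only finitely many systems \eqref{e:system} occur. Choosing one integral solution for each of them, we may assume that $(\chi_p,\lambda_O)$ is bounded.
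\medskip

\emph{Step 2: We glue a line bundle.}
For an orbit $O$, let $U_O$ be the union of the orbits whose closures contain $O$. Since $X_o$ is reduced and has finitely many orbits, invariant regular functions on invariant open sets are locally constant. Thus every connected invariant affine open set has a unique closed orbit $O$, and equals $U_O$. In particular, the sets $U_p$, for fixed points $p$, form an affine cover of $X_o$.

Every semi-invariant unit on $O$ extends to a semi-invariant function on $U_O$. The extension is a unit, because its zero set is closed, invariant, and disjoint from $O$. It follows that $M_{O'}\subset M_O$ whenever $O'$ lies in the closure of $O$.

Now let $U_O$ be a connected component of $U_p\cap U_{p'}$. The fixed points $p,p'$ are joined by a chain of one-dimensional orbits in the closure of $O$. By \eqref{e:system}, we have $\chi_{p'}-\chi_p\in M_O$. Hence we may choose units
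\[
g_{pp'}\in\cO^\times(U_p\cap U_{p'})
\]
of weight $\chi_{p'}-\chi_p$. Their \v Cech coboundary is invariant, and thus locally constant.

Let $C^\bullet$ be the alternating \v Cech complex of locally constant integer valued functions for this cover. The coboundary defines a class in $H^2(C^\bullet\otimes\bC^\times)$. The complex $C^\bullet\otimes\bC$ is the weight zero summand of the \v Cech complex of $\cO_{X_o}$. Therefore $H^2(C^\bullet\otimes\bC)=0$ by Proposition \ref{p:BL}.2. By the universal coefficient theorem, $H^2(C^\bullet\otimes\bC^\times)$ is finite. Its order is bounded, since $C^\bullet$ has bounded ranks and its differentials have entries in $\{0,\pm1\}$.

Multiply the solution of \eqref{e:system} by this order and raise the $g_{pp'}$ to the same power. After correction by locally constant units, they form a cocycle. We obtain a $\bT$-linearized line bundle $\cL$ with a generator of weight $\chi_p$ on $U_p$.
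\medskip

\emph{Step 3: We check positivity and degree.}
By \eqref{e:system}, the pullback of $\cL$ to $\overline Z$ has positive degree on every invariant curve. It is therefore ample \cite[Section 6.3]{CLS}, with moment polytope $\operatorname{conv}\{\chi_p\mid p\in Z\}$. Hence $\cL$ is ample, and
\[
(\cL^n)=n!\sum_Z\operatorname{vol}_{M_Z}\big(\operatorname{conv}\{\chi_p\mid p\in Z\}\big)
\]
is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degree}]
Let $\cL$ be the line bundle in Proposition \ref{p:small}. The obstructions to extending it over successive infinitesimal neighborhoods of $X_o$ in $\cX_\Delta$ lie in $H^2(X_o,\cO_{X_o})=0$. By Grothendieck's existence theorem, it extends to the base change of $\cX_\Delta$ to $\bC[\![\tau]\!]$. The extension is relatively ample and has the same degree on both fibers.

Thus $X$ has an ample line bundle of bounded degree over a field extension of $K$. The N\'eron--Severi group and its ample classes are unchanged under extensions of algebraically closed fields, so the same holds over $\overline K$.
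\end{proof}

\begin{proof}[Proof of Corollary \ref{c:yau}]
If $\mathcal C$ is finite, apply semistable reduction to one maximal degeneration in each class. Conversely, Theorem \ref{t:degree} and spreading out give a polarization of bounded degree on a general fiber of each degeneration. Such polarized manifolds form a bounded family by \cite{KM83} and Matsusaka's big theorem.
\end{proof}

\section{Shafarevich finiteness}\label{s:shaf}

\subsection{Monodromy}
Let $f:\mathcal Y\to U^\circ$ be a family as in Theorem \ref{t:shaf}. Let $\bV\subset R^nf_*\bC$ be the smallest local subsystem whose fibers contain $H^{n,0}$. Its dual is the local system of solutions of the Picard--Fuchs equation. Hence $\rk\bV\leq\rho$, and $\bV$ extends to $U$.

We use two results of Deligne \cite{Del87}. First, a polarizable complex variation of Hodge structure is a direct sum of variations with irreducible underlying local systems, and the variation on each such local system is unique up to a shift of indices. Second, on a fixed smooth variety, only finitely many rational local systems of given rank underlie polarizable integral variations of Hodge structure.

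At the maximal degeneration, let $\ell$ be as in \eqref{e:ell}. By Poincar\'e duality, there is an integral class $\delta$, taken modulo torsion, with $\ell(\alpha)=\int\alpha\cup\delta$. Thus
\[
N^n\alpha=\pm\kappa\,\ell(\alpha)\delta.
\]
Let $\bV_\bZ$ be the local system of lattices generated by the monodromy translates of $\delta$.

\begin{prop}\label{p:monodromy}
We have $\bV=\bV_\bZ\otimes\bC$. For the families in Theorem \ref{t:shaf}, there are only finitely many possibilities for $\kappa$ and for the variation of Hodge structure $\bV_\bZ$ together with its cup product form.
\end{prop}

\begin{proof}
Decompose $R^nf_*\bC$ into variations with irreducible local systems. Since $h^{n,0}=1$, a single summand contains $H^{n,0}$, and this summand is $\bV$. By Lemma \ref{l:kappa}, applied after a base change, $\ell$ is nonzero on $\bV$. Hence $\delta\in N^n\bV$, and its translates span $\bV$ by irreducibility. Thus $\bV_\bZ$ is a polarizable integral variation of Hodge structure. It extends as such to $U$, since its local monodromy at the missing points is trivial.

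By Deligne's theorem, we may fix the rational local system $\bV_\bZ\otimes\bQ$. We may also fix the point of $\overline U\setminus U$ at which the family degenerates maximally. For every $g\in\pi_1(U)$,
\begin{equation}\label{e:trace}
\tr(gN^n\mid\bV)=\pm\kappa\,\ell(g\delta),
\end{equation}
with a sign independent of $g$. The left side depends only on the data just fixed. It is nonzero for some $g$, because the $g\delta$ span $\bV$. Fix such a $g$.

Now $\ell(g\delta)$ is a nonzero integer. Moreover, $\kappa\geq e^{-n}$ by Lemma \ref{l:kappa}, since a base change of order $b$ multiplies $\kappa$ by $b^n$. Thus \eqref{e:trace} leaves only finitely many values of $\kappa$.

The vector $\delta$ spans the image of $N^n$. After scaling an isomorphism between two of the rational local systems, we may therefore assume that it preserves $\delta$, and hence $\bV_\bZ$. It preserves the Hodge structure by irreducibility, as the weight is $n$ and the top Hodge piece has type $(n,0)$. Finally, once $\kappa$ and the sign are fixed, \eqref{e:trace} determines all products $\int g\delta\cup\delta$. By monodromy invariance, these determine the cup product on $\bV_\bZ$.
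\end{proof}

\subsection{Proof of main theorem}

\begin{lem}\label{l:torelli}
Fix an integer $D$ and a polarized integral Hodge structure $P$ of weight $n$ with $P^{n,0}\neq0$. Up to isomorphism, only finitely many $n$-dimensional CY manifolds admit a polarization of degree at most $D$ and an isometric embedding of Hodge structures from $P$ into their primitive integral middle cohomology modulo torsion.
\end{lem}

\begin{proof}
By boundedness, all polarized CY manifolds of dimension $n$ and degree at most $D$ occur in a smooth polarized family $\pi$ of CY manifolds over a smooth base $B$ of finite type. An isometric embedding is a Hodge class of fixed norm in the polarized weight zero variation $\Hom(P,(R^n\pi_*\bZ)_{\rm prim})$. By \cite{CDK95}, the space of Hodge classes of bounded norm is algebraic and finite over $B$. Being an isometric embedding is a locally constant condition on this space.

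Stratify the space of such embeddings into finitely many smooth connected varieties. Along each stratum, the line $H^{n,0}$ is the image of $P^{n,0}$ under a flat map, and is therefore flat. Its derivative is the contraction of the Kodaira--Spencer class with a holomorphic volume form. This contraction is an isomorphism $H^1(T)\to H^1(\Omega^{n-1})$, so the Kodaira--Spencer map vanishes along the stratum. Hence all fibers over that stratum are isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:shaf}]
Suppose that there is a sequence of families $\mathcal Y^1,\mathcal Y^2,\dots$ satisfying (1) and (2) whose geometric generic fibers are pairwise nonisomorphic. By Proposition \ref{p:monodromy}, we may assume that they have the same $\kappa$ and the same variation $\bV_\bZ$ with its cup product form.

After a base change of order at most $e$, each family is essentially semistable with Yukawa coupling at most $e^n\kappa$. By Theorem \ref{t:degree} and spreading out, there is an integer $D$ such that, for each $i$, all but finitely many fibers $\mathcal Y^i_u$ have a polarization of degree at most $D$.

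For $i\neq j$, the relative isomorphism scheme of $\mathcal Y^i$ and $\mathcal Y^j$ is a countable union of schemes of finite type, none of which dominates $U$. Its image is therefore countable. Thus we can choose $u\in U$ so that all $\mathcal Y^i_u$ are defined, have a polarization of degree at most $D$, and are pairwise nonisomorphic.

Since $H^2=H^{1,1}$, cup product with any class in $H^2$ kills $H^{n,0}$. The common kernel of these products is a local system, so it contains $\bV$. Hence $(\bV_\bZ)_u$ is primitive for every polarization of each $\mathcal Y^i_u$. Applying Lemma \ref{l:torelli} with $P=(\bV_\bZ)_u$ gives a contradiction.
\end{proof}

\end{document}
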